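\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Concentration, Segment Domains, and a Volume Sphere Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a closed, simply connected Riemannian \(n\)-manifold with sectional curvature at least \(1\) is homeomorphic to a sphere once its volume exceeds \(C(\log n)^{5/2}n^{-1/2}\) times that of the unit sphere. Here \(C\) is a universal constant. Earlier volume sphere theorems require about half the volume of the unit sphere, and complex projective spaces show that our threshold is optimal up to the logarithm. Well above the threshold the diameter is close to \(\pi\). If simple connectivity is dropped, a slightly larger threshold forces the fundamental group to be that of a spherical space form.
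\end{abstract}
\maketitle

Given a closed, connected Riemannian manifold \(M\) of dimension \(n\geq2\) with \(\sec M\geq1\), we call
\[\theta=\theta(M):=\frac{\vol M}{\vol S^n}\]
its \emph{volume ratio}, where \(S^n\) is the unit sphere. Volume comparison gives \(\theta\leq1\). It also shows that \(\theta>\frac12\) forces \(\diam M>\frac\pi2\), and then \(M\) is homeomorphic to \(S^n\) by the theorem of Grove and Shiohama \cite{GS}.

In \cite{GP}, Grove and Petersen went just below this value. Their work shows that if \(\theta>\frac12-\epsilon(n)\), then \(M\) is topologically a sphere or a real projective space; see \cite{PSW} for the smooth types in the almost extremal case. In \cite{Pro} (see also \cite{PW}), Pro bounded a further invariant, the sagitta, and found that the manifolds whose volume is almost maximal for this bound are spheres and lens spaces. These results concern manifolds that are close to an extremal model, and the tolerance comes from a compactness argument.

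Every manifold in these classifications is covered by a sphere. This raises the question of how large the volume ratio can be when \(M\) is \emph{not} covered by a sphere. The best upper bound we know of is the one just described, slightly below \(\frac12\). On the other hand, \(\theta(\mathbb{C}P^{n/2})\) is asymptotic to \((2\pi n)^{-1/2}\). Our main result says that the second number is the correct one, up to a logarithm.

\begin{theorem}\label{main}
There is a universal constant \(C\) such that the following hold for every \(n\geq2\) and every closed, connected Riemannian \(n\)-manifold \(M\) with \(\sec M\geq1\).
\begin{enumerate}[(1)]
\item If \(M\) is simply connected, then
\[(\pi-\diam M)^4\,\theta(M)\leq C\,\frac{(\log n)^{5/2}}{\sqrt n}.\]
\item If \(\theta(M)>C(\log n)^{5/2}/\sqrt n\), then the universal cover of \(M\) is homeomorphic to \(S^n\).
\item If \(\theta(M)>C(\log n)^{9/2}/\sqrt n\), then \(\pi_1(M)\) acts freely and orthogonally on some round sphere.
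\end{enumerate}
\end{theorem}

In particular, for any fixed \(v>0\) and all sufficiently large \(n\), every \(M\) with \(\theta(M)\geq v\) is a topological spherical space form.

As in \cite{GP,Pro}, we regard the segment domain at \(p\in M\) as a subset of \(S^n\). Identify \(S^n\) with the unit sphere of \(\R\oplus T_pM\). For \(x\in M\), let \(u\in T_pM\) be the initial direction of a segment from \(p\) to \(x\), chosen in a Borel way, and set
\[L_px:=\big(\cos\dist(p,x),\ \sin\dist(p,x)\,u\big)\in S^n.\]
We write \(|vw|\) for distance in \(S^n\) and put \(|xy|_p:=|L_px\;L_py|\). The map \(L_p\) cuts \(M\) open along the cut locus of \(p\), and \(|xy|_p\) measures how far apart this moves \(x\) and \(y\). In a lens space, most points have close neighbors that are moved far away from them. The main step of the proof is that this does not happen when \(M\) is simply connected and has large volume. Let \(\mu\) be the normalized volume measure of \(M\), and set
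\begin{equation}\label{parameters}
\omega:=\frac{(\log n)^{5/2}}{\theta\sqrt n},\qquad r:=\sqrt{\frac{\log n}{\omega n}},\qquad \eps:=\sqrt\omega,\qquad \eta:=e^{-nr^2/30}.
\end{equation}

\begin{proposition}\label{inj}
There are universal constants \(\omega_0,C>0\) with the following property. If \(M\) is simply connected, \(\sec M\geq1\), and \(\omega\leq\omega_0\), then for every \(p\in M\) there is an open set \(W_p\subset M\) with \(\mu(W_p)\geq1-3\eta\) such that
\[x,x'\in W_p\ \text{ and }\ \dist(x,x')<10r\quad\Longrightarrow\quad|xx'|_p\leq C\eps.\]
\end{proposition}

\begin{remark}
No compactness argument is used to obtain the constants, but they are large, so Theorem \ref{main} gives nothing new in low dimensions. We do not know whether the logarithms can be removed. We also do not determine the smooth structure in Part (2); positively curved exotic spheres have recently been constructed in \cite{HLY}.
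\end{remark}

\subsection*{Examples}
The following spaces show the role of the threshold and of the hypotheses.

\begin{example}
For \(n=2m\), the Fubini--Study metric on \(\mathbb{C}P^m\) with \(1\leq\sec\leq4\) has diameter \(\frac\pi2\) and
\[\theta=\frac{1}{2\cdot4^m}\binom{2m}{m}\sim\frac1{\sqrt{2\pi n}}.\]
So in even dimensions, Parts (1) and (2) are optimal up to the factor \((\log n)^{5/2}\).
\end{example}

\begin{example}
A round lens space \(S^n/\mathbb{Z}_m\), with \(\mathbb{Z}_m\) acting by complex scalars, has \(\theta=1/m\) and diameter \(\frac\pi2\). So Part (1) needs simple connectivity.
\end{example}

\begin{example}
For \(i,j\geq2\), the spherical join \(\R P^i*\R P^j\) is a simply connected Alexandrov space with curvature \(\geq1\), diameter \(\frac\pi2\), and \(\theta=\frac14\). It is not a sphere. The product metric on \(S^2\times S^{n-2}\) with \(\mathrm{Ric}=n-1\) has volume ratio tending to \(2/e\). So Part (2) extends neither to Alexandrov spaces nor to lower Ricci bounds.
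\end{example}

In Section \ref{concsec} we record the comparison and concentration estimates that we need. The use of concentration of measure under a curvature bound goes back to Gromov and Milman \cite{GM}. In Section \ref{packsec} we show that \(L_p\) breaks a small ball into at most \(30/\theta\) small pieces, apart from a part that we discard. In Section \ref{sheetsec} we assemble these pieces into an open manifold \(\E\) that lies over \(M\) with finitely many sheets. In Section \ref{embedsec} we find a large domain with concave boundary in \(\E\), show that it embeds in \(M\), and deduce Proposition \ref{inj}. That section combines two known techniques: soap bubbles and the smoothing of partially convex distance functions \cite{Gr,Wu}, and Morse theory on path spaces in the manner of Frankel's theorem \cite{Fr,Wi,FMR}. Theorem \ref{main} is proved in Section \ref{diamsec}.

\section{Concentration on the Segment Domain}\label{concsec}

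Throughout, \(\sec M\geq1\), and \(C,c\) are positive universal constants whose values may change. We let \(\sigma\) be the normalized measure on \(S^n\), put \(o:=(1,0)\in S^n\), and write \(\ell_x:=\cos\dist(x,\cdot)\). Thus \(\ell_p(x)=\langle o,L_px\rangle\). The map \(L_p\) is injective, and it is continuous off the cut locus of \(p\), which is a closed null set.

For a unit vector \(u\in T_pM\) and \(s\in[0,\pi]\), the hinge version of Toponogov's theorem \cite{CE} says
\begin{equation}\label{hinge}
\ell_x(\exp_p su)\geq\big\langle L_px,(\cos s,\sin s\,u)\big\rangle.
\end{equation}
In particular,
\begin{equation}\label{top}
\ell_x(y)\geq\langle L_px,L_py\rangle,\quad\text{that is,}\quad\dist(x,y)\leq|xy|_p.
\end{equation}
If \(m\) is the midpoint of a segment from \(x\) to \(x'\), then (\ref{top}) with \(p=m\) gives
\begin{equation}\label{mid}
\ell_x+\ell_{x'}\geq2\cos\big(\tfrac12\dist(x,x')\big)\,\ell_m.
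\end{equation}
Bishop's bound for the Jacobian of \(\exp_p\) reads
\begin{equation}\label{bishop}
(L_p)_*\mu\leq\theta^{-1}\sigma.
\end{equation}

For \(\lambda\geq0\) and \(v,w\in S^n\), let
\[Z(\lambda):=\int e^{\lambda\langle o,w\rangle}\,d\sigma(w),\qquad k_\lambda(v,w):=\frac{e^{\lambda\langle v,w\rangle}}{Z(\lambda)},\]
and let \(P_\lambda\) be the operator on \(L^2(\sigma)\) with kernel \(k_\lambda\).

\begin{lemma}\label{kernel}
Let \(\lambda>0\).
\begin{enumerate}[(1)]
\item \(P_\lambda\) acts on spherical harmonics of degree \(j\) by a number \(m_j>0\), where \(m_0=1\) and \(m_{j+1}\leq\frac\lambda n m_j\). If \(\lambda\leq n\), then \(m_1\geq\frac{\lambda}{3n}\).
\item For \(0\leq\lambda'\leq\lambda\) we have \(Z(\lambda)/Z(\lambda')\leq e^{(\lambda^2-\lambda'^2)/2n}\). If \(\lambda\leq n\), then also \(Z(\lambda)/Z(\lambda')\geq e^{(\lambda^2-\lambda'^2)/6n}\).
\item If \(\nu\) is a finite measure on \(S^n\) and \(b>0\), then
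\[\nu\Big\{v\ \Big|\ \int k_\lambda(v,w)\,d\nu(w)\leq b\Big\}\leq b.\]
\end{enumerate}
\end{lemma}

\begin{proof}
By the Funk--Hecke formula, \(m_j=I_{\alpha+j}(\lambda)/I_\alpha(\lambda)>0\), where \(\alpha=\frac{n-1}2\) and \(I_\alpha\) is the modified Bessel function. The Bessel recurrence gives
\[m_j-m_{j+2}=\frac{n+1+2j}{\lambda}\,m_{j+1}.\]
Hence \(m_{j+1}\leq\frac\lambda nm_j\). If \(\lambda\leq n\), then \(m_2\leq m_1\), so \(1\leq(1+\frac{n+1}\lambda)m_1\). This proves Part (1). Part (2) follows by integrating \(Z'/Z=m_1\).

By Part (1), the kernel \(k_\lambda-1\) is positive semidefinite. So the set \(A\) in Part (3) satisfies
\[\nu(A)^2\leq\iint_{A\times A}k_\lambda\,d\nu\,d\nu\leq b\,\nu(A).\qedhere\]
\end{proof}

From now until the proof of Theorem \ref{main} we assume \(\omega\leq\omega_0\), where \(\omega_0\) is a sufficiently small universal constant. Since \(\theta\leq1\), this makes \(n\) as large as we like, and it gives
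\begin{equation}\label{sizes}
\theta\geq n^{-1/2},\qquad r(\log n)^2=\theta\eps,\qquad \eta=n^{-1/(30\omega)}\leq r\leq\eps.
\end{equation}
For \(v\in S^n\), let \(\sigma_v\) be the probability measure \(k_{n/2}(v,\cdot)\,\sigma\).

\begin{lemma}\label{conc}
Let \(\tau\) be \(\sigma\) or one of the measures \(\sigma_v\).
\begin{enumerate}[(1)]
\item A \(1\)-Lipschitz function on \(S^n\) differs from its \(\tau\)-mean by less than \(r\) outside a set of \(\tau\)-measure less than \(\theta\eta\).
\item Two sets of \(\tau\)-measure at least \(\theta\eta\) are at distance less than \(r\).
\item Let \(\beta\) be a measure on \(M\) with \((L_p)_*\beta\leq\theta^{-1}\tau\), for instance \(\beta=\mu\) and \(\tau=\sigma\). If \(\beta(A)\geq\eta\), then \(\beta\{x\mid|xA|_p\geq r\}<\eta\).
\end{enumerate}
\end{lemma}

\begin{proof}
The Bakry--\'Emery curvature of \(\tau\) is at least \(n-1-\frac n2\geq\frac n3\). So a \(1\)-Lipschitz function exceeds its mean by \(s\) with probability at most \(e^{-ns^2/6}\) \cite[Chapter 5]{BGL}. By (\ref{sizes}), \(2e^{-nr^2/24}<\theta\eta\), and Part (1) follows. If two sets are at distance at least \(r\), then the distance function from the first differs from its mean by at least \(r/2\) on all of one of them. That set has measure at most \(e^{-nr^2/24}\). This gives Part (2), and Part (3) follows from it.
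\end{proof}

\section{Packing Bound}\label{packsec}

Fix \(p\in M\), and set
\[\rho:=100\,r\log n,\qquad t:=12\rho\log n=1200\,\theta\eps,\qquad K:=30/\theta.\]
Call a subset of \(M\) \emph{separated} if \(|yy'|_p\geq t\) for any two of its points \(y\neq y'\).

\begin{lemma}\label{pack}
There is an open set \(X\subset M\), disjoint from the cut locus of \(p\), such that \(\mu(X)\geq\frac12\) and, for every \(x\in M\), every separated subset of \(X\cap B(x,\rho)\) has at most \(K\) points.
\end{lemma}

\begin{proof}
Put \(b:=\log n\), and define \(\lambda\in(0,n]\) by \(\lambda^2=n/(b\rho^2)\). Let \(X\) be the set of points \(y\) off the cut locus of \(p\) with
\[\int k_\lambda(L_py,L_pz)\,d\mu(z)>\tfrac12.\]
By Part (3) of Lemma \ref{kernel}, \(\mu(X)\geq\frac12\).

Suppose \(y_1,\dots,y_J\in X\cap B(x,\rho)\) are separated, where \(J=\lfloor K\rfloor+1\leq31\sqrt n\). Write \(v_i:=L_py_i\) and \(g_i(z):=k_\lambda(v_i,L_pz)\). Let \(E_i\) be the set of \(z\in M\) such that
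\begin{enumerate}[(a)]
\item \(\langle v_i,L_pz\rangle>\langle v_j,L_pz\rangle\) for all \(j\neq i\), and
\item \(\lambda\ell_{y_i}(z)\leq\lambda\ell_x(z)+2\).
\end{enumerate}
The sets \(E_i\) are disjoint by (a). We claim that \(\int_{E_i}g_i\,d\mu\geq\frac14\).

Where (a) fails for the index \(j\), we have \(g_i(z)\leq e^{\lambda\langle v_i+v_j,L_pz\rangle/2}/Z(\lambda)\), and \(|v_i+v_j|\leq2\cos(t/2)\). By (\ref{bishop}) and Lemma \ref{kernel}, the integral of \(g_i\) over the set where (a) fails is at most
\[\frac J\theta\,\frac{Z(\lambda\cos(t/2))}{Z(\lambda)}\leq31n\exp\Big(-\frac{\lambda^2t^2}{6\pi^2n}\Big)\leq\frac{31}n.\]

For (b) we use \(y_i\) as the base point. Put \(o':=L_{y_i}x\), so that \(|o-o'|\leq\rho\), and put \(w:=L_{y_i}z\). By (\ref{top}), \(g_i(z)\leq k_\lambda(o,w)\) and \(\ell_x(z)\geq\langle o',w\rangle\). So where (b) fails we have \(\lambda\langle o-o',w\rangle>2\), and therefore
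\[g_i(z)\leq e^{-2b}\,\frac{e^{\lambda\langle o+b(o-o'),w\rangle}}{Z(\lambda)}.\]
Now \(|o+b(o-o')|^2=1+(b+b^2)|o-o'|^2\). By (\ref{bishop}) at \(y_i\) and Lemma \ref{kernel}, the integral of \(g_i\) over the set where (b) fails is at most
\[\theta^{-1}e^{-2b}\exp\Big(\frac{\lambda^2(b+b^2)\rho^2}{2n}\Big)\leq\theta^{-1}e^{-b}\leq n^{-1/2}.\]
Since \(\int g_i\,d\mu>\frac12\) and \(n\) is large, the claim follows.

On \(E_i\), (\ref{top}) and (b) give \(g_i(z)\leq e^2k_\lambda(o,L_xz)\). So by (\ref{bishop}) at \(x\),
\[\frac J4\leq e^2\int k_\lambda(o,L_xz)\,d\mu(z)\leq\frac{e^2}\theta.\]
As \(4e^2<30\), this contradicts \(J>K\).
\end{proof}

\section{Separating the Sheets}\label{sheetsec}

We keep the notation of Section \ref{packsec}. A \emph{chain} is a finite sequence in \(X\) whose consecutive points satisfy \(|yy'|_p<t\). For \(y\in X\) and \(0<s\leq\rho\), let \(Q(y,s)\) be the set of points joined to \(y\) by a chain in \(B(y,s)\). Let \(q(y,s)\) be the largest cardinality of a separated subset of \(Q(y,s)\). This is lower semicontinuous in \(y\), and \(1\leq q(y,s)\leq K\) by Lemma \ref{pack}.

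The \(t\)-balls for \(|\cdot|_p\) about a maximal separated subset cover \(Q(y,s)\). Since \(Q(y,s)\) is connected by chains,
\begin{equation}\label{small}
|yy'|_p\leq3Kt\leq C\eps\qquad\text{for all }y'\in Q(y,s).
\end{equation}
If \(y,y'\in X\), \(|yy'|_p<r\), and \(s+r\leq\rho\), then \(Q(y,s)\subset Q(y',s+r)\) by (\ref{top}). Hence
\begin{equation}\label{mono}
q(y,s)\leq q(y',s+r).
\end{equation}

We first look for a range of radii in which the sets \(Q(y,s)\) do not merge. A merger would double \(q\), and there is room for only about \(\log n\) doublings.

\begin{lemma}\label{nomerge}
There are a radius \(s\leq\rho-100r\) and a Borel set \(X'\subset X\) with \(\mu(X')\geq\frac14\) such that the following holds. If \(y,y'\in X'\), \(\dist(y,y')<40r\), and \(y'\in Q(y,s+99r)\), then \(y'\in Q(y,s+41r)\).
\end{lemma}

\begin{proof}
Let \(q(s)\in[1,K]\) be a median of \(q(\cdot,s)\) on \(X\). The sets where \(q(\cdot,s)\geq q(s)\) and where \(q(\cdot,s)\leq q(s)\) then both have measure at least \(\frac14\). Consider the radii \(100jr\) for \(1\leq j\leq\lfloor\log n\rfloor\). Since \(2^{\lfloor\log n\rfloor-1}>30\sqrt n\geq K\), there are two consecutive ones, \(s\) and \(s+100r\), with
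\[q(s+100r)<2q(s).\]
Let \(X'\) be the set of \(y\in X\) with
\[q(y,s+r)\geq q(s)\quad\text{and}\quad q(y,s+99r)\leq q(s+100r).\]
By (\ref{mono}) and Part (3) of Lemma \ref{conc}, \(\mu(X\setminus X')<2\eta\).

Take \(y,y'\) as in the statement. Both \(Q(y,s+r)\) and \(Q(y',s+r)\) lie in \(Q(y,s+99r)\). If they were at \(|\cdot|_p\)-distance at least \(t\) from each other, we would get \(q(y,s+99r)\geq2q(s)\), which is false. So some point of the first is at \(|\cdot|_p\)-distance less than \(t\) from some point of the second. This gives a chain from \(y\) to \(y'\) in \(B(y,s+41r)\).
\end{proof}

\begin{proposition}\label{sheets}
There are a Riemannian \(n\)-manifold \(\E\), not necessarily complete or connected, a local isometry \(\Phi:\E\to M\), an open set \(W\subset M\) with \(\mu(W)>1-\eta\), and a continuous section \(\iota:W\to\E\) of \(\Phi\) with the following properties. The set \(W\) is disjoint from the cut locus of \(p\), and for \(x,x'\in W\):
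\begin{enumerate}[(1)]
\item every fiber of \(\Phi\) has at most \(K\) points;
\item \(\Phi\) maps \(B(\iota x,18r)\) bijectively onto \(B(x,18r)\), and the \(17r\)-neighborhood of \(\iota(W)\) has compact closure;
\item if \(|xx'|_p<r\), then \(\dist(\iota x,\iota x')<r\);
\item if \(\dist(\iota x,\iota x')<18r\), then \(|xx'|_p\leq C\eps\).
\end{enumerate}
\end{proposition}

\begin{proof}
Let \(Y\subset X'\) be a finite set that is \(r\)-dense in \(X'\) for \(|\cdot|_p\). For \(y,y'\in Y\) with \(\dist(y,y')<40r\), write \(y\approx y'\) if \(y'\in Q(y,s+41r)\). This holds in particular if \(|yy'|_p<t\). In this situation \(B(y',s+41r)\subset B(y,s+81r)\), and the same is true with \(y\) and \(y'\) exchanged. So Lemma \ref{nomerge} shows that \(\approx\) is symmetric, and that it is transitive on any three points with mutual distances less than \(40r\).

Let \(\E\) be the disjoint union of the \emph{sheets} \(\{y\}\times B(y,20r)\), \(y\in Y\), with \((y,x)\) and \((y',x)\) identified when \(y\approx y'\). By the previous paragraph this is an equivalence relation. Two sheets are either glued along their whole overlap in \(M\) or are disjoint in \(\E\). Hence \(\E\) is a Hausdorff manifold. Give it the metric that makes \(\Phi[y,x]:=x\) a local isometry. Distinct points over \(x\) are represented by a separated subset of \(X\cap B(x,20r)\), so (1) follows from Lemma \ref{pack}.

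Let \(W\) be the set of \(x\) off the cut locus of \(p\) with \(|xy|_p<2r\) for some \(y\in Y\), and put \(\iota x:=[y,x]\). This is independent of \(y\) because \(4r<t\). Lemma \ref{conc} gives \(\mu(W)>1-\eta\).

Since \(B(x,18r)\subset B(y,20r)\), uniqueness of path lifting shows that \(B(\iota x,18r)\) is the copy of \(B(x,18r)\) in the sheet of \(y\). The \(17r\)-neighborhood of \(\iota(W)\) lies in finitely many closed balls of radius \(19r\), one in each sheet. This proves (2).

Finally, let \(\iota x=[y,x]\) and \(\iota x'=[y',x']\) as above. If \(|xx'|_p<r\), then \(|yy'|_p<5r<t\). So \(y\approx y'\) and \(\iota x'=[y,x']\), which proves (3). If \(\iota x'\in B(\iota x,18r)\), then \(\iota x'\) lies in the sheet of \(y\). So \(y\approx y'\), and (4) follows from (\ref{small}).
\end{proof}

\section{Concave Domains and the Embedding of the Sheets}\label{embedsec}

So far we have not used simple connectivity. It enters through the next lemma. Let \(N=\{\phi\leq0\}\) be a compact domain in a Riemannian \(n\)-manifold, where \(\phi\) is smooth and \(0\) is a regular value. We say that \(\partial N\) is \emph{\((n-2)\)-concave} if \(\nabla^2\phi\) has negative trace on every \((n-2)\)-plane tangent to \(\partial N\). We allow \(\partial N=\emptyset\).

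\begin{lemma}\label{frankel}
Let \(M\) be simply connected, let \(\Phi:\E\to M\) be a local isometry, and let \(N\subset\E\) be a compact, connected domain with \((n-2)\)-concave boundary. Then \(\Phi\) is injective on \(N\).
\end{lemma}

\begin{proof}
Add a thin open collar \(\{0<\phi<\delta_0\}\) to \(N\) to get a connected open set \(N^+\). We may assume that in the collar \(\phi\) has no critical points and its level sets are \((n-2)\)-concave. Let \(\psi:=\chi\circ\phi\), where \(\chi\) is smooth, vanishes on \((-\infty,0]\), has \(\chi'>0\) on \((0,\delta_0)\), and tends to \(\infty\) at \(\delta_0\).

Let \(\mathcal P\) be the space of triples \((a,\gamma,b)\), where \(a,b\in N^+\) and \(\gamma:[0,1]\to M\) is a piecewise smooth path from \(\Phi a\) to \(\Phi b\). It is path connected, because \(N^+\) is connected and \(M\) is simply connected. Consider
\[\Psi(a,\gamma,b):=\tfrac12\int_0^1|\gamma'|^2+\psi(a)+\psi(b).\]
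At a critical point, \(\gamma\) is a geodesic with \(\gamma'(0)=\nabla\psi(a)\) and \(\gamma'(1)=-\nabla\psi(b)\), where we identify tangent spaces by \(d\Phi\). If \(\gamma\) is constant, then \(a,b\in N\) and \(\Psi=0\). Otherwise \(a\) and \(b\) lie in the collar, and \(\gamma\) is orthogonal to the level sets of \(\phi\) at both ends. On a parallel field \(V\) orthogonal to \(\gamma\), the second variation of \(\Psi\) is then
\[-\int_0^1R(V,\gamma',\gamma',V)+\chi'(\phi(a))\,\nabla^2\phi_a(V,V)+\chi'(\phi(b))\,\nabla^2\phi_b(V,V).\]
These fields form a space of dimension \(n-1\), and the form above has negative trace on each of its hyperplanes. So it has at least two negative eigenvalues. Thus every critical point with \(\Psi>0\) has index at least \(2\).

Below any given level, pass to broken geodesics as in \cite[\S16]{Mi}. We get a function on a finite-dimensional manifold, with compact sublevel sets and the same indices. As in \cite[\S22]{Mi}, perturb it to have nondegenerate critical points away from its minimum set, still of index at least \(2\). Attaching cells of dimension at least \(2\) does not join path components. So for every \(\delta>0\), any two points of \(\{\Psi=0\}\) are joined by a path in \(\{\Psi<\delta\}\).

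Let \(\Delta:=\{(a,b)\in N\times N\mid\Phi a=\Phi b\}\). As \(\delta\to0\), the projection of \(\{\Psi<\delta\}\) to \(N^+\times N^+\) lies in arbitrarily small neighborhoods of the compact set \(\Delta\). Hence \(\Delta\) is connected. Since \(\Phi\) is locally injective, the diagonal is open and closed in \(\Delta\), so it is all of \(\Delta\).
\end{proof}

We now construct such a domain in the manifold \(\E\) of Proposition \ref{sheets}. Put \(H:=nr/4\). The first step is a soap bubble; see \cite{Ma} for the facts used about sets of finite perimeter. Part (2) below is the barrier property of \cite{CC}.

\begin{lemma}\label{bubble}
There is a nonempty compact set \(\Omega\) in the closed \(r\)-neighborhood of \(\iota(W)\) such that:
\begin{enumerate}[(1)]
\item \(\mu\{x\in W\mid\dist(\iota x,\Omega)\geq2r\}<\eta\);
\item if \(\phi\) is smooth near \(y\in\Omega\), \(\nabla\phi(y)\neq0\), and \(\phi|_\Omega\) has a local maximum at \(y\), then \(\operatorname{div}(\nabla\phi/|\nabla\phi|)(y)\leq H\).
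\end{enumerate}
\end{lemma}

\begin{proof}
The closed \(r\)-neighborhood of \(\iota(W)\) is compact. So among its subsets of finite perimeter there is a minimizer \(E\) of
\[\mathcal F(E):=\Per E-H\vol E.\]
Let \(\Omega\) be the support of the restriction of the volume measure to \(E\).

Suppose the set \(A\) in (1) has \(\mu(A)\geq\eta\). Let \(A_s\) be the open \(s\)-neighborhood of \(\iota(A)\). Then \(\vol A_s\geq\eta\vol M\) for all \(s>0\), while
\[\vol A_r\leq K\vol M<e^{Hr}\eta\vol M\]
by Proposition \ref{sheets} and (\ref{sizes}). By the coarea formula and Gronwall's inequality, \(\Per A_s<H\vol A_s\) for some \(s\in(0,r)\). This set is at positive distance from \(\Omega\), so \(\mathcal F(E\cup A_s)<\mathcal F(E)\), a contradiction. This proves (1), and shows that \(\Omega\neq\emptyset\).

For (2), subtract \(\dist(y,\cdot)^4\) from \(\phi\) to make the maximum strict. Suppose that \(\xi:=\nabla\phi/|\nabla\phi|\) has \(\operatorname{div}\xi>H\) on a small ball \(U\) about \(y\). For \(s\) slightly below \(\phi(y)\), the set \(E_s:=E\cap U\cap\{\phi>s\}\) has positive volume and is, up to a null set, compactly contained in \(U\). For almost every such \(s\), the divergence theorem gives
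\begin{align*}
H\vol E_s<\int_{E_s}\operatorname{div}\xi&\leq\Per\big(E;U\cap\{\phi>s\}\big)-\mathcal H^{n-1}\big(E\cap U\cap\{\phi=s\}\big)\\
&=\Per E-\Per(E\setminus E_s).
\end{align*}
So \(\mathcal F(E\setminus E_s)<\mathcal F(E)\), again a contradiction.
\end{proof}

The bound on mean curvature in Lemma \ref{bubble} turns into \((n-2)\)-concavity at distance \(r\) from \(\Omega\). For a symmetric bilinear form \(B\), let \(T(B)\) be the sum of its \(n-2\) largest eigenvalues. This is the maximum of the traces of \(B\) on \((n-2)\)-planes, so \(T\) is convex and monotone.

\begin{lemma}\label{domain}
There is a compact domain \(N\subset\E\) with \((n-2)\)-concave boundary that contains the \(12r\)-neighborhood of \(\Omega\).
\end{lemma}

\begin{proof}
Let \(f:=\dist(\cdot,\Omega)\) and \(U:=\{r<f<15r\}\). By Part (2) of Proposition \ref{sheets}, \(U\) has compact closure and each of its points is joined to \(\Omega\) by a segment. On \(U\) the function \(f\) is locally semiconcave, so it has a second order Taylor expansion almost everywhere. We first show that at every such point \(x\in U\), its Hessian \(B\) satisfies
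\begin{equation}\label{hess}
T(B)\leq-nr/2.
\end{equation}

Let \(\gamma:[0,l]\to\E\) be a segment from \(y\in\Omega\) to \(x\), where \(l=f(x)\). Identify the tangent spaces along \(\gamma\) by parallel transport, and put \(u:=\gamma'\). Then \(\nabla f(x)=u\) and \(B(u,\cdot)=0\). To see the latter, note that \(h:=\frac l2+\dist(\gamma(\frac l2),\cdot)\) is smooth near \(x\), and \(h\geq f\) with equality along \(\gamma\) near \(x\). So \(\nabla^2h-B\) is semidefinite and vanishes on \((u,u)\). It therefore has \(u\) in its kernel, as does \(\nabla^2h\).

Let \(\Pi\subset u^\perp\) have dimension \(n-1-j\), where \(j\in\{1,2\}\). Write \(\xi\in T_y\E\) as \(\xi=\xi_0u+\xi_1+\xi_2\), with \(\xi_1\in\Pi\) and \(\xi_2\) orthogonal to \(\Pi\) and \(u\). Apply the second variation formula to the field \(\xi_0u+\xi_1+(1-s/l)\xi_2\) along \(\gamma\). Since \(\sec\geq1\), we get
\[\dist\big(\exp_y\xi,\ \exp_x(\xi_0u+\xi_1)\big)\leq l-\frac l2|\xi_1|^2+\frac1{2l}|\xi_2|^2+O(|\xi|^3).\]
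If \(\exp_y\xi\in\Omega\), the left side is at least
\[f(\exp_x(\xi_0u+\xi_1))=l+\xi_0+\tfrac12B(\xi_1,\xi_1)+o(|\xi|^2).\]
So for every \(\delta>0\), the function
\[\phi(\exp_y\xi):=\xi_0+\frac12B(\xi_1,\xi_1)+\frac l2|\xi_1|^2-\frac1{2l}|\xi_2|^2-\delta|\xi|^2\]
has a local maximum on \(\Omega\) at \(y\). Apply Part (2) of Lemma \ref{bubble} and let \(\delta\to0\). As \(n\) and \(nr^2\) are large,
\[\tr_\Pi B\leq H+\frac jl-(n-1-j)\,l\leq\frac{nr}4+\frac2r-(n-3)r\leq-\frac{nr}2.\]
Since \(u\) is an eigenvector of \(B\) with eigenvalue \(0\), we have \(T(B)=\tr_\Pi B\) for one of these subspaces \(\Pi\). This proves (\ref{hess}).

Next we smooth \(f\) by Richberg's method \cite{Ri} (cf. \cite{Wu,Gr}). Cover \(\{11r\leq f\leq14r\}\) by the interiors of finitely many sets \(\{\chi_i=1\}\), where each \(\chi_i:\E\to[0,1]\) is smooth and supported in a coordinate ball \(U_i\) compactly contained in a chart in \(U\). Let \(f_i\) be a mollification of \(f\) in that chart.

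The distributional Hessian of \(f\) is locally bounded above, and its singular part is nonpositive. Moreover \(f\) is Lipschitz, and \(T\) is convex and monotone. So, freezing the coefficients of the metric, we get from (\ref{hess}) that \(T(\nabla^2f_i)\leq-nr/4\) on \(U_i\) for all sufficiently fine mollifications. Choose \(\delta\in(0,r/10)\) so small that \(T(\nabla^2(f_i-\delta\chi_i))<0\) for all of these. Then choose the mollifications so that \(|f_i-f|<\delta/4\) on \(U_i\).

Let \(\tilde f\) be a regularized minimum, of width much smaller than \(\delta\), of the functions \(f_i-\delta\chi_i\) on the sets \(U_i\). The \(i\)th function does not contribute near \(\partial U_i\). So \(\tilde f\) is smooth near \(\{11r\leq f\leq14r\}\), and \(|\tilde f-f|<r/4\) there. Its Hessian is a convex combination of the forms \(\nabla^2(f_i-\delta\chi_i)\) plus a nonpositive form. Hence \(T(\nabla^2\tilde f)<0\).

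Take a regular value \(s\) of \(\tilde f\) with \(|s-13r|<r/4\), and set
\[N:=\{f\leq12r\}\cup\{12r\leq f\leq14r,\ \tilde f\leq s\}.\qedhere\]
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{inj}]
Let \(W':=\{x\in W\mid\dist(\iota x,\Omega)<2r\}\), so that \(\mu(W')>1-2\eta\). Consider the equivalence relation on \(W'\) generated by \(|xx'|_p<r\). It has finitely many classes, and they are open. By Lemma \ref{conc}, they cannot be divided into two groups that both have measure at least \(\eta\). Since \(\eta\) is small, it follows that one class \(W_p\) has measure at least \(\eta\), and then that \(\mu(W_p)\geq1-3\eta\).

By Part (3) of Proposition \ref{sheets}, the union of the balls \(B(\iota x,10r)\), \(x\in W_p\), is connected. It lies in the domain \(N\) of Lemma \ref{domain}, hence in a single component of \(N\). So \(\Phi\) is injective on this union by Lemma \ref{frankel}.

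Now let \(x,x'\in W_p\) with \(\dist(x,x')<10r\). The point \(x'\) has a preimage in \(B(\iota x,10r)\), and by injectivity this preimage is \(\iota x'\). Part (4) of Proposition \ref{sheets} gives \(|xx'|_p\leq C\eps\).
\end{proof}

\section{Diameter and Topological Identification}\label{diamsec}

We now use Proposition \ref{inj} at all base points at once. It implies that the change from one segment domain to another is almost linear, hence almost odd. This produces two points that look antipodal from almost everywhere.

\begin{lemma}\label{antipodes}
If \(M\) is simply connected and \(\omega\leq\omega_0\), there are \(z,z'\in M\) such that
\[\mu\big\{y\ \big|\ |L_yz+L_yz'|>C\sqrt\eps\big\}\leq9\eta.\]
\end{lemma}

\begin{proof}
Fix \(p\in M\). By Lemma \ref{conc}, every closed set \(A\subset S^n\) with \(r\)-neighborhood \(A^r\) satisfies \(\sigma(A)\leq(L_p)_*\mu(A^r)+\eta\). By Strassen's theorem \cite{St}, there is then a random pair \((w,z)\), with \(w\) distributed as \(\sigma\) and \(z\) as \(\mu\), such that \(|w\;L_pz|\leq r\) with probability at least \(1-\eta\). Adjoin a random point \(z'\) so that \((-w,z')\) has the same law as \((w,z)\). By Fubini's theorem it suffices to show that, for each fixed \(y\in M\),
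\begin{equation}\label{prob}
\operatorname{Prob}\big(|L_yz+L_yz'|>C\sqrt\eps\big)\leq9\eta.
\end{equation}

Choose a finite subset of \(W_y\) whose image under \(L_p\) is \(r\)-dense in \(L_p(W_y)\). For \(v\in S^n\), let \(x_v\) be the first point of this subset whose image is nearest to \(v\). Define \(\Theta:S^n\to S^n\) by \(\Theta(v):=L_yx_v\). If \(x\in W_y\) and \(|v\;L_px|<4r\), then \(\dist(x,x_v)\leq|xx_v|_p<10r\). So by Proposition \ref{inj} at \(y\),
\begin{equation}\label{theta}
x\in W_y\ \text{ and }\ |v\;L_px|<4r\quad\Longrightarrow\quad|\Theta(v)-L_yx|\leq C\eps.
\end{equation}
By (\ref{bishop}) and Part (1) of Lemma \ref{conc}, \(|\int L_y\,d\mu|\leq r+\eta\). Using the pair \((w,z)\) and (\ref{theta}), we get
\begin{equation}\label{mean}
\Big|\int\Theta\,d\sigma\Big|\leq C\eps.
\end{equation}

Let \(k:=k_{n/2}\) and \(P:=P_{n/2}\), with eigenvalues \(m_j\) as in Lemma \ref{kernel}. We claim that
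\begin{equation}\label{stable}
\|P\Theta\|^2_{L^2(\sigma)}\geq m_1^2-C\eps.
\end{equation}
For \(x,q\in M\), let \(\beta^q_x\) be the measure \(k(L_qx,L_q\,\cdot)\,\mu\) on \(M\). By (\ref{top}) and (\ref{bishop}),
\[\beta^q_x\leq\beta^x_x\qquad\text{and}\qquad(L_q)_*\beta^q_x\leq\theta^{-1}\sigma_{L_qx}.\]
Apply Part (3) of Lemma \ref{kernel} to \((L_q)_*(\mu|_{W_y})\) for \(q=p\) and for \(q=y\). It shows that the set \(G\) of \(x\in W_y\) with
\[\beta^p_x(W_y)>\tfrac14\qquad\text{and}\qquad\beta^y_x(W_y)>\tfrac14\]
has \(\mu(G)\geq\frac12-3\eta\). Fix \(x\in G\), and let
\[A:=\{x'\in W_y\mid\langle L_yx,L_yx'\rangle>m_1-r\},\qquad A':=\{x'\in W_y\mid\dist(x',A)<r\}.\]
The \(\sigma_v\)-mean of \(\langle v,\cdot\rangle\) is \(m_1\). So Part (1) of Lemma \ref{conc} gives
\[\beta^x_x(A)\geq\beta^y_x(A)\geq\tfrac14-\eta\geq\eta.\]
By Part (3) of that lemma at the base point \(x\), the set \(\{\dist(\cdot,A)\geq r\}\) has \(\beta^x_x\)-measure less than \(\eta\). Hence \(\beta^p_x(A')\geq\frac14-\eta\geq\eta\). By Part (2), all but \(\eta\) of the mass of \(\sigma_{L_px}\) lies within distance \(r\) of \(L_p(A')\).

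Now let \(|v\;L_px|<r\). There is a rotation that takes \(L_px\) to \(v\) and moves no point by more than \(r\). So all but \(\eta\) of the mass of \(\sigma_v\) lies within distance \(2r\) of \(L_p(A')\). At such points \(\langle L_yx,\Theta\rangle\geq m_1-C\eps\), by (\ref{theta}) and by Proposition \ref{inj} applied to a point of \(A'\) and a nearby point of \(A\). Therefore
\[|P\Theta(v)|=\Big|\int\Theta\,d\sigma_v\Big|\geq m_1-C\eps.\]
This holds for every \(v\) at distance less than \(r\) from \(L_p(G)\). By Lemma \ref{conc}, these points have \(\sigma\)-measure at least \(1-\eta\), and (\ref{stable}) follows.

Write \(\Theta=\Theta_0+\Theta_1+\Theta_{\geq2}\) according to the degree of spherical harmonics. We have \(\|\Theta\|=1\), \(m_1\geq\frac16\), and \(m_j\leq m_1/2\) for \(j\geq2\). With (\ref{mean}), this gives
\[\|P\Theta\|^2\leq C\eps^2+m_1^2-\tfrac34m_1^2\|\Theta_{\geq2}\|^2.\]
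So \(\|\Theta_{\geq2}\|^2\leq C\eps\) by (\ref{stable}). Since \(\Theta_1\) is odd, it follows that
\[|\Theta(v)+\Theta(-v)|\leq C\sqrt\eps\]
on a set of \(\sigma\)-measure at least \(\frac12\).

With probability at least \(1-9\eta\), all of the following hold: \(w\) is within \(r\) of a point \(v\) of this set; \(z,z'\in W_y\); \(|w\;L_pz|\leq r\); and \(|(-w)\;L_pz'|\leq r\). In that event (\ref{theta}), applied at \(v\) and at \(-v\), gives \(|L_yz+L_yz'|\leq C\sqrt\eps\). This proves (\ref{prob}).
\end{proof}

\begin{proof}[\bf Proof of Parts 1 and 2 of Theorem \ref{main}]
Part (1) says that \(\pi-\diam M\leq C\omega^{1/4}\). This is trivial if \(\omega>\omega_0\), so assume \(\omega\leq\omega_0\). Take \(z,z'\) from Lemma \ref{antipodes}, and set
\[D:=\ell_z+\ell_{z'},\qquad q:=\omega^{-1/2}\log n\in[2,n].\]
We estimate the norm of \(D\) in \(L^q(\mu)\) from both sides. We use the standard fact that, for \(2\leq s\leq n\), the \(L^s(\sigma)\)-norms of \(\langle o,\cdot\rangle\) and of its positive part lie between \(c\sqrt{s/n}\) and \(C\sqrt{s/n}\).

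For almost every \(y\), the gradient \(\nabla D(y)\) is the \(T_yM\)-component of \(L_yz+L_yz'\). Since \(\eta^{1/q}=e^{-1/(30\sqrt\omega)}\),
\[\|\nabla D\|_q\leq C\sqrt\eps+2(9\eta)^{1/q}\leq C\omega^{1/4}.\]
By (\ref{bishop}) and (\ref{sizes}),
\[\|D\|_2\leq\|D\|_{\log n}\leq C\,\theta^{-1/\log n}\sqrt{\frac{\log n}n}\leq C\omega^{1/4}\sqrt{\frac qn}.\]
Since \(\mathrm{Ric}\geq n-1\), the measure \(\mu\) satisfies the logarithmic Sobolev inequality with constant \(n-1\) \cite[Chapter 5]{BGL}. This inequality gives \(\frac{d}{ds}\|D\|_s^2\leq\frac1{n-1}\|\nabla D\|_s^2\) for \(s\geq2\), as in \cite{AS}. Hence
\[\|D\|_q^2\leq\|D\|_2^2+\frac q{n-1}\|\nabla D\|_q^2\leq C\omega^{1/2}\,\frac qn.\]

On the other hand, let \(m\) be the midpoint of a segment from \(z\) to \(z'\). By the Bishop--Gromov inequality, each ball about \(m\) has \(\mu\)-measure at least the \(\sigma\)-measure of a ball of the same radius in \(S^n\). So (\ref{mid}) gives
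\[\|D\|_q\geq2\cos\big(\tfrac12\dist(z,z')\big)\,\|(\ell_m)_+\|_q\geq c\,\cos\big(\tfrac12\dist(z,z')\big)\sqrt{\frac qn}.\]
Comparing the last two displays, we get \(\pi-\dist(z,z')\leq C\omega^{1/4}\). This proves Part (1).

The universal cover \(\tilde M\) has \(\theta(\tilde M)\geq\theta(M)\). So under the hypothesis of Part (2), Part (1) gives \(\diam\tilde M>\frac\pi2\). Then \(\tilde M\) is homeomorphic to \(S^n\) by \cite{GS}.
\end{proof}

\begin{proof}[\bf Proof of Part 3 of Theorem \ref{main}]
Let \(\Gamma:=\pi_1(M)\), which we may assume is nontrivial, and let \(\omega\) be the number (\ref{parameters}) for \(M\). The hypothesis says that \(\omega(\log n)^2\) is as small as we like. We work in \(\tilde M\), which is a topological sphere by Part (2). We have \(\theta(\tilde M)=|\Gamma|\,\theta(M)\leq1\), so \(|\Gamma|\leq\sqrt n\). By Part (1) there are \(z,z'\in\tilde M\) with
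\[\delta:=\pi-\dist(z,z')\leq C\big(\omega/|\Gamma|\big)^{1/4}.\]
By the triangle inequality, \(\ell_z+\ell_{z'}\leq\delta\) everywhere.

Let \(G\) be a nontrivial subgroup of \(\Gamma\), and put \(F:=\sum_{g\in G}\ell_{gz'}\). This function is \(G\)-invariant and \(G\) acts freely, so \(F\) attains its minimum at two distinct points \(x,x'\). By (\ref{mid}),
\[\min F\geq\cos\big(\tfrac12\dist(x,x')\big)\min F,\]
so \(F\geq0\). Hence \(\frac1{|G|}\sum_{g\in G}\ell_{hgz}\leq\delta\) everywhere, for every \(h\in\Gamma\). Fix \(p\in\tilde M\). Averaging (\ref{hinge}) over the points \(hgz\), we conclude that
\begin{equation}\label{average}
\Big|\frac1{|G|}\sum_{g\in G}L_p(hgz)\Big|\leq\delta.
\end{equation}

Let \(\Gamma\) act by right translation on the functions \(\Gamma\to\mathbb{C}^{n+1}\), with the normalized \(L^2\)-norm. The function \(\xi(h):=L_p(hz)\) is a unit vector. By (\ref{average}), its projection to the \(G\)-fixed vectors has norm at most \(\delta\), for every nontrivial subgroup \(G\). Decompose the space into orthogonal irreducible representations \(V_i\), and write \(\xi=\sum\xi_i\) accordingly. Averaging over the conjugates of \(G\) and using Schur's lemma, we get
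\begin{equation}\label{schur}
\sum_i\|\xi_i\|^2\,\frac{\dim V_i^G}{\dim V_i}\leq\delta^2.
\end{equation}

Since \(\Gamma\) acts freely on a sphere, its Sylow subgroups are cyclic or generalized quaternion \cite[VI.9]{Br}. So any two subgroups of the same prime order are conjugate, and there are at most \(\log_2|\Gamma|\) conjugacy classes of subgroups of prime order.

Suppose \(\Gamma\) does not act freely on the unit sphere of any \(V_i\). Then each \(V_i\) has \(V_i^G\neq0\) for some \(G\) of prime order. Also \(\dim V_i\leq|\Gamma|^{1/2}\). Summing (\ref{schur}) over representatives of the conjugacy classes gives
\[|\Gamma|^{-1/2}\leq\delta^2\log_2|\Gamma|\leq C\,|\Gamma|^{-1/2}\,\omega^{1/2}\log n.\]
This is false when \(\omega(\log n)^2\) is small. So \(\Gamma\) acts freely and orthogonally on the unit sphere of some \(V_i\).
\end{proof}

\end{document}
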